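\documentclass[a4paper,11pt]{article}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sq}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\sfr}{\mathfrak{s}}
\newcommand{\bfr}{\mathfrak{b}}
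\DeclareMathOperator{\Var}{Var}

\title{The dyadic subdivision of the Gaussian free field is a branched polymer just beyond the $c=1$ barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\leftskip=2truecm \rightskip=2truecm \small
\noindent{\bfseries Summary.} The subdivision of the unit square into dyadic squares of comparable size with respect to a Gaussian free field is a discretisation of Liouville quantum gravity, defined for every matter central charge $c<25$. The number $N$ of subdivided squares is the total progeny of a branching process with an absorbing barrier, whose critical drift corresponds to $c=1$. We prove that there is $c_*>1$ such that, for $1<c<c_*$, one has $P(N=n)\sim C\e^{-\beta n}n^{-3/2}$, and the adjacency graph of the subdivision, conditioned on $N=n$ and rescaled, converges to the Brownian continuum random tree. No asymptotic of this form holds for $c\le1$. Thus, in this model, the branched polymer phase predicted in physics begins exactly at $c=1$. The proof identifies the scaling limit of the generating function of $N$ as $c\downarrow1$, and then shows that the square-root singularity of the limit is already present for fixed $c$.
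\par}

\section{Introduction}
Let $h$ be a whole-plane Gaussian free field (GFF) with covariance $-\log|z-w|$. We fix its additive constant by requiring its average over $\Sq=[0,1]^2$ to be $x>0$, and we denote its law by $P^x$. Let $Q>0$ and put
\[c=25-6Q^2,\qquad a=Q\log2.\]
A dyadic square $S\subset\Sq$ of side $2^{-k}$ has \emph{generation} $|S|=k$ and \emph{height} $X_S=h(S)-ak$, where $h(S)$ is the average of $h$ over $S$. Starting from $\Sq$, we cut every square of positive height into its four children. A square of non-positive height is left intact and is called a \emph{cell}. Let $T$ be the tree of the squares that get cut and let $N=\#T$. If $N<\infty$, there are $3N+1$ cells. They form a planar graph $\mathsf G$, two cells being adjacent if they share a segment.

Subdivisions of this kind go back to Duplantier and Sheffield \cite{DS}. Gwynne, Holden, Pfeffer and Remy \cite{GHPR} proposed them as a model of Liouville quantum gravity with matter central charge $c$, including the range $1<c<25$, in which the subdivision may never end. The version with averages over squares is due to Ang, Park, Pfeffer and Sheffield \cite{APPS}. They showed that, conditionally on the number of squares, a change of $c$ amounts to weighting by a power of the determinant of the Laplacian, as in Polyakov's definition of the theory.

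If the height increments in different branches were independent, then $N$ would be the total progeny of a killed branching random walk, with critical drift $Q=2$. Aldous' conjecture on the tail of this quantity was proved and sharpened in \cite{AB,Aid,AHZ}. For branching Brownian motion, Maillard \cite{Mai} obtained local asymptotics for the number of absorbed individuals. The probability that it equals $n$ is of order $n^{-2}(\log n)^{-2}$ at the critical drift and $n^{-1-d}$ at a stronger drift. In our units, $d=4/\gamma^2$ is the ratio of the roots $\gamma\le4/\gamma$ of $\lambda^2-2Q\lambda+4$. Writing these probabilities as $n^{\gamma_s-2}$, one recognises the string susceptibility exponent $\gamma_s=1-4/\gamma^2$ of Knizhnik, Polyakov and Zamolodchikov \cite{KPZ}. Weaker drifts were treated in \cite{BBHM,Cor}.

For $c>1$ the roots are complex; this is the \emph{$c=1$ barrier}. It has been predicted since the 1980s that a surface of large finite volume then degenerates into a \emph{branched polymer}: $\gamma_s$ equals $1/2$, and the scaling limit is a random tree \cite{DFJ,Cat}. Simulations show this clearly only for large $c$. David \cite{Dav} argued that it holds as soon as $c>1$, but only beyond a crossover volume which diverges very fast as $c\downarrow1$. For the dyadic subdivision, a branched polymer under a finite-volume conditioning was predicted in \cite[Section 2.2]{GHPR} and \cite[Section 6]{APPS}.

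The closest rigorous result is that of Bhatia, Gwynne and Sung \cite{BGS}. They consider a different model, a variant of the planar maps of \cite{AG}, built by gluing independent gaskets. They prove convergence to the continuum random tree when the map is conditioned to be finite and its \emph{perimeter} tends to infinity. They also report that attempts to treat the dyadic subdivision have failed, because the effect of the conditioning on the field is hard to describe. Here we treat the subdivision, conditioned on its \emph{volume}. We begin by locating the transition.

\begin{proposition}\label{prop_barrier}
If $c\le1$, then $E^x[N]<\infty$ and $\sum_nP^x(N=n)z^n$ has radius of convergence $1$. If $1<c<25$, the radius of convergence is greater than $1$.
\end{proposition}

Our first theorem describes the crossover. An asterisk indicates a probability or an expectation at $c=1$.

\begin{theorem}\label{th_cross}
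There are numbers $\Lambda=\Lambda(c)>0$, tending to $0$ as $c\downarrow1$, and $\sfr(x)\in(0,\infty)$, such that for all $x>0$ and $u\ge0$, with $\lambda=u\e^u$,
\[\lim_{c\downarrow1}\ \Lambda^{-1}\Big(1-E^x\big[\e^{-\lambda\Lambda N};N<\infty\big]\Big)=\lambda E^{x,*}[N]+\sfr(x)\e^u.\]
\end{theorem}

As a function of $\lambda$, the limit has a square-root singularity at $\lambda=-1/\e$, that is, at $u=-1$. This suggests the following statement, which is our main result. The Brownian continuum random tree \cite{Ald} is the measured metric space coded by a normalised Brownian excursion.

\begin{theorem}\label{th_main}
There exists $c_*>1$ such that for every $c\in(1,c_*)$ there are $\beta(c)>0$ and $\varkappa(c)>0$ with the following properties, valid for every $x>0$.
\begin{enumerate}
\item For some $C(c,x)\in(0,\infty)$,
\[P^x(N=n)\sim C(c,x)\,\e^{-\beta(c)n}\,n^{-3/2}\quad\text{as }n\to\infty.\]
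\item Under $P^x(\,\cdot\mid N=n)$, the graph $\mathsf G$, with its graph distance divided by $\varkappa(c)\sqrt n$ and with the uniform probability measure, converges in law to the Brownian continuum random tree for the Gromov--Hausdorff--Prokhorov topology.
\end{enumerate}
Moreover, $\beta(c)\sim\Lambda(c)/\e$ as $c\downarrow1$.
\end{theorem}

\begin{remark}
By Proposition \ref{prop_barrier}, the first assertion fails for every $c\le1$, whatever the value of $\beta\ge0$. The number $c_*$ comes from a compactness argument and is not explicit. We expect Theorem \ref{th_main} to hold up to $c=25$, and the analogues of the asymptotics of \cite{Mai} to hold for $c\le1$, but we prove neither. We keep $x$ fixed and let $n\to\infty$. The regime $x\to\infty$ given $N<\infty$, which appears in the discussion in \cite{APPS}, is not considered.
\end{remark}

\begin{remark}
Several tools are borrowed. Moving the barrier to obtain an equation for the generating function is the idea behind \cite{Nev,Mai}. For branching Brownian motion, the parametrisation $\lambda=u\e^u$ appears when one linearises the differential equation studied in \cite{Mai}. We also use the block-spin decomposition of Gaw\k{e}dzki and Kupiainen \cite{GK}, Nummelin's splitting technique \cite{Num} and an argument of Marckert and Mokkadem \cite{MM}.
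\end{remark}

Section \ref{sec_first} introduces two Markov structures and gives bounds on the survival probability. Section \ref{sec_linear} deals with the linearised equation at $c=1$. In Section \ref{sec_lln} we prove a law of large numbers for large finite trees. Its error probability is exponentially small, uniformly for $c$ near $1$, and this is what replaces a description of the conditioned field. Theorem \ref{th_cross} is proved in Section \ref{sec_cross}. In Section \ref{sec_prelim} we cut the surface into independent pieces, and Section \ref{sec_main} contains the proof of Theorem \ref{th_main}. Two Gaussian computations are left to the appendix.

\section{First results}\label{sec_first}

\subsection{Notation and the two Markov structures}
Let $\hat T$ consist of $T$ and the cells, so that $\#\hat T=4N+1$. Let $T_k$ and $\hat T_k$ be the parts of generation $k$. We write $N_{<k}$ and $N_{\ge k}$ for the numbers of squares of $T$ of generation $<k$ and $\ge k$. A square is \emph{interior} if it does not touch $\partial\Sq$. The positive homothety from $\Sq$ onto $S$ is $\tau_S$, and $3S$ is the concentric square with three times the side. The letters $b,C$ denote positive constants which may change from line to line. Limits in $Q$ are taken as $Q\uparrow2$, and $\ep_Q=(2-Q)\log2$.

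The Cameron--Martin norm of $h$ is given by $\|g\|^2=\frac1{2\pi}\int|\nabla g|^2$. Every closed subspace of the Cameron--Martin space defines a \emph{component} of $h$, and orthogonal subspaces define independent components.

\paragraph{Coarse states.} Let $\zeta_k$ be the component defined by the functions with zero average on every dyadic square of the plane of side $2^{-k}$. Put
\[h_k=h-\zeta_k,\qquad\cG_k=\sigma(h_k),\qquad\eta_k=h_{k+1}-h_k.\]
Then $\hat T_k$ and $T_k$ are $\cG_k$-measurable. The fields $\eta_k(2^{-k}\cdot)$ are i.i.d.\ and $\mathbb Z^2$-stationary. Testing against functions with zero averages shows that the distribution $\Delta h_k$ is a function, constant on each square of side $2^{-k}$. By interior elliptic estimates, $h_k$ and $\eta_k$ are therefore locally of class $C^{3/2}$. The same estimates and Poincar\'e's inequality on $3S$ give, for $g$ in the Cameron--Martin space of $\eta_k$,
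\begin{equation}\label{eq_CM}
\sum_{|S|=k}\|g\circ\tau_S\|_{C^{3/2}(\Sq)}^2\le C\|g\|^2.
\end{equation}
The variables $e_S=\|\eta_{|S|}\circ\tau_S\|_{C^{3/2}(\Sq)}$ have a common law with Gaussian tails.

Let $\cM$ be the space of Lipschitz functions on $\Sq$ with constant Laplacian, equipped with the uniform norm and the pointwise order. For $m\in\cM$, let $X(m)$ be its average, $L(m)$ its Lipschitz constant and $L'(m)\le\infty$ the $\frac12$-H\"older seminorm of $\nabla m$. The \emph{coarse state} of a square $S$ of generation $k$ is $m_S=h_k\circ\tau_S-ak$, so that $X(m_S)=X_S$. If $S'$ is a child of $S$, then $X_{S'}$ is a non-degenerate Gaussian variable given $\cG_k$, and
\begin{equation}\label{eq_contr}
L(m_{S'})\le\tfrac12(L(m_S)+e_S),\qquad L'(m_{S'})\le2^{-3/2}(L'(m_S)+e_S).
\end{equation}
We write $P_m$ when the field on $\Sq$ is $m+\zeta_0$, and we set
\[M_QF(m)=E_m\sum_{|S|=1}F(m_S),\qquad M=M_2.\]
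Note that $M_QF(m)=MF(m+\ep_Q)$.

Given $h(\Sq)$, the average of $h$ on the circle of radius $\delta$ around $z\in\Sq$ has variance $\log\frac1\delta+2\int_\Sq\log|z-w|\,\dd w+\text{const}+o(1)$. Subtracting $\Var h_0(z)$, we see that the corresponding average of $\zeta_0$ has variance $\log\frac1\delta+V(z)+\text{const}+o(1)$, where $V\ge0$ is Lipschitz and $\mathbb Z^2$-periodic. Since $\zeta_0=\eta_0+\zeta_1$,
\begin{equation}\label{eq_var}
\Var\eta_0(z)=\log2+V(z)-V(2z).
\end{equation}
This has two consequences. First,
\begin{equation}\label{eq_eigen}
Mr_\gamma=\varrho_\gamma r_\gamma,\quad\text{where}\quad r_\gamma(m)=\int_\Sq\e^{\gamma m(z)+\gamma^2V(z)/2}\,\dd z,\quad\varrho_\gamma=2^{(\gamma-2)^2/2}.
\end{equation}
By Jensen's inequality, $r_\gamma\ge\e^{\gamma X}$. Second, for fixed $\gamma$ and $A\ge0$, and all $S$ of generation $k$,
\begin{equation}\label{eq_moment}
E_m\big[\e^{\gamma X_S+AL(m_S)}\big]\le C\,2^{k(\gamma^2/2-\gamma Q)}\e^{\gamma X(m)+CL(m)}.
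\end{equation}
Indeed, $X_S$ is within $L(m_S)$ of $h_k(z)-ak$, where $z$ is the centre of $S$. By \eqref{eq_contr} and independence, level $j<k$ contributes a factor at most $\e^{\gamma^2\Var\eta_j(z)/2}(1+C2^{j-k})$, and \eqref{eq_var} telescopes.

\paragraph{Fine states.} Coarse states are regular, but distinct squares do not evolve independently given their coarse states. We therefore need a second description. Let $\cH(S)$ be the space of functions in $H_0^1(S)$ with zero average, and let $\xi_S$ be the corresponding component. The \emph{fine state} of $S$ is
\[\phi_S=(h-\xi_S)\circ\tau_S-a|S|.\]
We regard it as an element of the vector space $\cE$ of consistent families $(\phi(R))_R$ of averages over the dyadic squares $R\subset\Sq$ which, for interior $R$, are the averages of a function $\phi(z)$ with constant Laplacian on the open square. Put $X(\phi)=\phi(\Sq)$ and
\[|\phi|_l=\max_{|R|=l}|\phi(R)|+\sup\{|\phi(z)|:\operatorname{dist}(z,\partial\Sq)\ge2^{-l-2}\}.\]
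We write $\bP_\phi$ when the field is $\phi+\xi$, with $\xi=\xi_\Sq$. The components $\xi_S$ of non-overlapping squares are independent. This gives the \emph{branching property}: given $\cF_k=\sigma(h-\sum_{|S|=k}\xi_S)$, the squares of generation $k$ evolve independently, with laws $\bP_{\phi_S}$. The same holds for any finite family of non-overlapping squares.

For a function $F$ on $\cE$, put $\bar F(m)=E_m[F(\phi_\Sq)]$. Then $E^x[F(\phi_S)\mid\cG_{|S|}]=\bar F(m_S)$. A function $F$ on $\cE$, which may depend on $Q$, is \emph{tame} if it is bounded and Lipschitz for some $|\cdot|_l$, uniformly in the values of $Q$ considered. In that case $\bar F$ is bounded and Lipschitz on $\cM$.

\begin{lemma}\label{lem_shift}
Let $D$ be an interior square of generation $l$ and let $S_0$ be a child of $\Sq$ not containing $D$. For each $\psi\in\cE$ there is a smooth, compactly supported $g_\psi\in\cH(\Sq)$ with $\|g_\psi\|_{C^3}\le C_l|\psi|_l$ and the following property. Adding $\psi$ to $\phi$ and adding $g_\psi$ to $\xi$ have the same effect on $\phi_D$, and on the heights of the squares of generations $1,\dots,l$ outside $S_0$. The height of $S_0$ is lower by $4X(\psi)$ after the second operation than after the first.

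In particular, if $\Upsilon$ is a bounded measurable function of $\phi_D$ and of these heights outside $S_0$, then $\phi\mapsto\bE_\phi[\Upsilon]$ is $C_l\|\Upsilon\|_\infty$-Lipschitz for $|\cdot|_l$.
\end{lemma}
\begin{proof}
Multiply $\psi$ by a cutoff equal to $1$ on $D$ and supported within distance $2^{-l-1}$ of $D$. Add bumps in the other squares of generation $l$, so that the averages agree with those of $\psi$ outside $S_0$ and the total average is zero. The result has constant Laplacian on $D$, hence is orthogonal to $\cH(D)$, and so it changes $\phi_D$ by $\psi\circ\tau_D$. The last assertion follows from the Cameron--Martin formula.
\end{proof}

\subsection{Two convexity inequalities}
The mean height of the children of $S$ is $X_S-a$. By convexity, the sum of $\e^{X/Q}$ over the children is at least $2\e^{X_S/Q}$. Summing over $T$, we get
\begin{equation}\label{eq_path}
\sum_{S\in T}\e^{X_S/Q}\le3N+1\quad\text{if }N<\infty.
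\end{equation}
Similarly, if $X_S>0$, the sum of $(X+2a)_+$ over the children is at least $(X_S+2a)+2a$. Hence $2aN_{<k}$ is at most the sum of $(X+2a)_+$ over $T_k$ and the cells of generation at most $k$. At $Q=2$, the sum of $r_2(m_S)$ over these squares is a martingale, by \eqref{eq_eigen}. Since $(X+2a)_+\le Cr_2$, we obtain
\begin{equation}\label{eq_mean}
E^*_m[N]\le Cr_2(m).
\end{equation}

This proves the first half of Proposition \ref{prop_barrier}. Indeed, $N$ decreases with $Q$, so that $E^x[N]<\infty$ for $Q\ge2$. Moreover, \eqref{eq_path} applied to a child of $\Sq$ gives $P^x(N\ge n)\ge\e^{-C(\log n)^2}$ for large $n$.

\subsection{The survival probability}
A \emph{$t$-ray} is an infinite line of descent all of whose heights exceed $t$. Let $v_t(\phi)$ be the $\bP_\phi$-probability that a $t$-ray starts at $\Sq$, and $w_t(\phi)$ the probability that one starts at a child of $\Sq$. Thus $v_t=\Ind_{X>t}w_t=v_0(\cdot-t)$ and $v_0(\phi)=\bP_\phi(N=\infty)$. For $t\ne0$ put
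\[\rho_t=\Ind_{X\in I_t}\,w_t,\qquad I_t=(t\wedge0,\,t\vee0].\]

\begin{fact}\label{fact_thick}
If $Q<2$, then almost surely the interior of every dyadic square contains a point $z$ such that the heights of the squares containing $z$ tend to $+\infty$.
\end{fact}
To see this, sample $z$ from the $\gamma$-Liouville measure, with $Q<\gamma<2$. Under the rooted law, the field near $z$ is a GFF plus $-\gamma\log|\cdot-z|$ plus a continuous function \cite[Section 3.3]{DS}. The statement is unaffected by adding a locally bounded function to the field.

\begin{lemma}\label{lem_hazard}
Let $t>0$. Let $T'$ be obtained from $T$ by deleting some squares of height at most $t$, together with their descendants. Assume that this is done in a way adapted to $(\cF_k)$, possibly with independent randomisation. Then
\[\bE_\phi\Big[\exp\Big(\sum_{S\in T'}\rho_t(\phi_S)\Big);\ \#T'<\infty\Big]\le1.\]
\end{lemma}
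\begin{proof}
Given $\phi_S$, the product of $1-v_t$ over the children of $S$ has mean $1-w_t(\phi_S)$. The children outside $T'$ contribute factors equal to $1$. Since $(1-w_t)\e^{\rho_t}\le1-v_t$, the branching property shows that
\[\exp\Big(\sum_{S\in T',\,|S|<k}\rho_t(\phi_S)\Big)\prod_{S\in T',\,|S|=k}\big(1-v_t(\phi_S)\big)\]
is a supermartingale. Apply Fatou's lemma.
\end{proof}

The next lemma is proved in Appendix \ref{app_survival}. It says that, near $Q=2$, all survival probabilities have the same order of magnitude.

\begin{lemma}\label{lem_survival}
For $1.9\le Q<2$ there are numbers $\Lambda=\Lambda_Q>0$, tending to $0$, and an integrable function $Y$ of $\zeta_0$ not depending on $Q$, such that
\begin{equation}\label{eq_envelope}
w_t(\phi_\Sq)\le\Lambda\,\e^{\frac52(\sup m-t)}\,Y\qquad P_m\text{-almost surely}.
\end{equation}
Moreover, $\inf_Qv_0(\phi)/\Lambda>0$ whenever $X(\phi)>0$.
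\end{lemma}

By \eqref{eq_envelope} and dominated convergence, $E_m[v_t(\phi_R)v_t(\phi_{R'})]=o(\Lambda)$ for any two squares $R,R'$. Let $\mathcal S_{k,t}$ be the event that a $t$-ray starts at some square of $T_k$. By Bonferroni's inequality, for fixed $k$ and $t$, under $P_m$ or $P^x$,
\begin{equation}\label{eq_bonf}
P(\mathcal S_{k,t}\mid\cF_k)=\sum_{S\in T_k}v_t(\phi_S)-o(\Lambda)\quad\text{in }L^1.
\end{equation}
In the same way, $\bar w_0=M_Q\bar v_0-o(\Lambda)$ pointwise on $\cM$.

\section{The linearised equation}\label{sec_linear}
In this section $Q=2$. Let $f\ge0$ be a bounded, continuous, increasing function on $\cM$. A \emph{solution with source $f$} is an increasing Borel function $\chi$ such that
\[\chi=\Ind_{X>0}\,(f+M\chi),\qquad0\le\chi(m)\le C\e^{\frac52\sup m}.\]
A \emph{stationary law} is a probability measure $\pi$ on $\cM$ such that $\pi=\Ind_{X>0}\,\pi M$ and $\pi(\e^{AL})<\infty$ for every $A$. We then put $\hat\pi=\pi M$ and $\kappa=\hat\pi-\pi$. Our goal is to prove two uniqueness statements, and to compute the effect of a displacement of the barrier.

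We write $F=O_\gamma(\delta)$ if $|F|\le C\delta\e^{\gamma X+CL}$. Let $\cB_\gamma$ be the class of functions $F=O_\gamma(1)$ which satisfy
\[|F(m+g)-F(m)|\le C\|g\|_\infty\,\e^{\gamma X(m)+CL(m)+C\|g\|_\infty},\qquad m,g\in\cM.\]
Call $F$ \emph{homogeneous} if $F(m+y)=\e^{2y}F(m)$ for all $y\in\R$. An increasing homogeneous function belongs to $\cB_2$. With $Z$ a standard Gaussian variable, let
\[JF(m)=4E\big[F(m-a+\sqrt{\log2}\,Z)\big].\]
This is the mean operator of an ordinary branching random walk. Both $M$ and $J$ commute with the addition of constants. The following comparison is proved in Appendix \ref{app_mixing}.

\begin{lemma}\label{lem_mixing}
If $\frac32\le\gamma\le\frac52$ and $F\in\cB_\gamma$, then $(M-J)M^kF=O_\gamma(2^{-3k/8})$. If $F\in\cB_2$ is homogeneous and $MF=F$, then $F$ is a multiple of $r_2$.
\end{lemma}

For a smooth, compactly supported probability density $\varphi$ on $\R$, put $\tilde F=\int F(\cdot-s)\varphi(s)\,\dd s$.

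\begin{lemma}\label{lem_renewal}
Let $\chi$ be a solution. Then $\tilde\chi=\chi_\infty+O_{7/4}(1)$, where $M\chi_\infty=\chi_\infty$ and $\chi_\infty=\alpha Xr_2+\chi_1$, with $\alpha\ge0$ a constant and $\chi_1=O_2(1)$ homogeneous. If $\chi\le Cr_2$, then $\chi_\infty$ is a multiple of $r_2$.
\end{lemma}
\begin{proof}
Put $\sigma=\chi-M\chi=\Ind_{X>0}f-\Ind_{X\le0}M\chi$. If $F$ is increasing and $0\le F\le C\e^{\gamma\sup m}$, then $\tilde F\in\cB_\gamma$, because $\tilde F(m+g)$ lies between the two values $\tilde F(m\pm\|g\|_\infty)$. Hence $\tilde\chi\in\cB_{5/2}$, and the smoothing of $\Ind_{X>0}f$ is in $\cB_{3/2}$. The function $\Ind_{X\le0}M\chi$ is a difference of two such functions with $\gamma=\frac52$. Its smoothing vanishes for large $X$, so it is in $\cB_{3/2}$ too. Thus $\tilde\sigma\in\cB_{3/2}$.

Apply $M-J$ to the identity $\tilde\chi=\sum_{k<n}M^k\tilde\sigma+M^n\tilde\chi$ and let $n\to\infty$. Lemma \ref{lem_mixing} gives
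\[\tilde\chi-J\tilde\chi=\tilde\sigma+\sum_{k\ge0}(M-J)M^k\tilde\sigma=O_{3/2}(1).\]
Fix $m$ with $X(m)=0$ and put $u(y)=\e^{-2y}\tilde\chi(m+y)$. The last display says that
\[q(y):=u(y)-E[u(y+\sqrt{\log2}\,Z)]\quad\text{satisfies}\quad|q(y)|\le C\e^{CL(m)-y/2}.\]
Moreover $u(y)\le C\e^{CL(m)+y/2}$, and $u$ vanishes for $y<-C$, so that $q$ has Gaussian decay at $-\infty$. Hence $\hat q(\lambda)=\int\e^{-\lambda y}q(y)\,\dd y$ is analytic for $\operatorname{Re}\lambda>-\frac12$, and for $\operatorname{Re}\lambda>\frac12$,
\[\hat u(\lambda)-\hat q(\lambda)=\hat q(\lambda)\,\frac{2^{\lambda^2/2}}{1-2^{\lambda^2/2}}.\]
The right-hand side has Gaussian decay on vertical lines. The non-zero roots of the denominator satisfy $|\operatorname{Re}\lambda|\ge\sqrt{2\pi/\log2}>3$. We invert the transform and move the contour from $\operatorname{Re}\lambda=1$ to $\operatorname{Re}\lambda=-\frac14$, across the double root at $0$. This gives
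\[u(y)=\chi_0(m)y+\chi_1(m)+O(\e^{CL(m)-y/4}),\qquad|\chi_0(m)|+|\chi_1(m)|\le C\e^{CL(m)}.\]

Extend $\chi_0$ and $\chi_1$ homogeneously and put $\chi_\infty=X\chi_0+\chi_1$. The function $\chi_\infty-M\chi_\infty$ is $O_{7/4}(1)$, and along $m+y$ it equals $\e^{2y}$ times an affine function of $y$. It therefore vanishes, and so does $\chi_0-M\chi_0$. As $\chi_0=\lim_{y\to\infty}y^{-1}\e^{-2y}\tilde\chi(\cdot+y)$ is increasing, it is a multiple of $r_2$ by Lemma \ref{lem_mixing}. If $\chi\le Cr_2$, then $\chi_0=0$ and the same argument applies to $\chi_1$.
\end{proof}

\begin{proposition}\label{prop_linear}
There is at most one stationary law. Suppose that it exists and that there is a non-zero solution with source $0$. Then all solutions with source $0$ are multiples of one solution $H$, which is continuous on $\{X\ne0\}$ and satisfies
\begin{align}
\hat\pi\big(\Ind_{X\in I_t}\,MH(\cdot-t)\big)&=2|t|\,\e^{-2t},\qquad t\ne0,\label{eq_W}\\
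\lim_{k\to\infty}E_m\sum_{S\in T_k}H(m_S-t)&=\e^{-2t}H(m),\qquad t\in\R.\label{eq_limit}
\end{align}
\end{proposition}
\begin{proof}
Let $\pi$ be a stationary law. Under $\kappa$, the variable $|X|+L$ has all exponential moments and $X<0$ almost everywhere. The function $\gamma\mapsto\pi(r_\gamma)$ is the Laplace transform of a positive measure and is finite for $\gamma\le0$. Where it is finite, $(\varrho_\gamma-1)\pi(r_\gamma)=\kappa(r_\gamma)$ by \eqref{eq_eigen}, and the right-hand side is entire. By Landau's theorem, the abscissa of convergence of such a transform is a singular point. Hence $\pi(r_\gamma)<\infty$ for all $\gamma<2$. By H\"older's inequality, every function which is $O_{7/4}(1)$ is $\pi$-integrable.

For a solution $\chi$, with $\sigma=\chi-M\chi$, define
\[W(t)=\pi(\sigma(\cdot-t))+\kappa(\chi(\cdot-t)).\]
The function $F=\tilde\chi-\chi_\infty$ is integrable and $F-MF=\tilde\sigma$, whence $\pi(\tilde\sigma)=-\kappa(F)$. Applying this to translates, we obtain
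\begin{equation}\label{eq_wronski}
\int W(t+s)\varphi(s)\,\dd s=\kappa(\chi_\infty(\cdot-t))=\e^{-2t}\big(\kappa(\chi_\infty)-t\alpha\kappa(r_2)\big).
\end{equation}

Take first $\chi(m)=E_m\sum_{S\in T}f(m_S)$. By \eqref{eq_mean}, this is a solution with source $f$ and $\chi\le Cr_2$. Thus $\int W\varphi/\kappa(r_2)$ does not depend on $\pi$. Since $W(0-)=\pi(f)$, neither does $\pi(f)/\kappa(r_2)$. The permitted functions $f$ include $1$, are stable under products and generate the Borel $\sigma$-field. Hence $\pi$ is unique.

Now let $\chi=H$ be a non-zero solution with source $0$. Then $W(t)$ is the left-hand side of \eqref{eq_W} for $t<0$, and its negative for $t>0$. By \eqref{eq_wronski}, $\e^{2t}W(t)$ is affine in the sense of distributions. In view of the signs, $W(t)=-b_Ht\e^{-2t}$ almost everywhere. Here $b_H>0$, since by monotonicity $W(t)>0$ for large $-t$. Also, $b_H\int\e^{-2s}\varphi(s)\,\dd s=\alpha\kappa(r_2)$, so $\alpha>0$. We normalise $H$ by $b_H=2$.

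In particular, a solution with source $0$ which is bounded by $r_2$ vanishes. This applies to the decreasing limit of $E_m\sum_{T_k}r_2(m_S)$. By \eqref{eq_moment} and the Cauchy--Schwarz inequality, $E_m\sum_{T_k}F(m_S)\to0$ for every $F=O_2(1)$.

Let $H'$ be any non-zero solution with source $0$, and let $\varphi$ be supported in $[0,\delta]$. By monotonicity and Lemma \ref{lem_renewal}, on $\{X>0\}$,
\[H'(\cdot-t)\le\tilde H'(\cdot-t+\delta)=\tfrac12b_{H'}\e^{-2t+2\delta}\tilde H+O_2(1)\le\tfrac12b_{H'}\e^{-2t+2\delta}H+O_2(1).\]
There is a similar lower bound with $-2\delta$. Since $E_m\sum_{T_k}H(m_S)=H(m)$, we get $E_m\sum_{T_k}H'(m_S-t)\to\frac12b_{H'}\e^{-2t}H(m)$. For $t=0$ this is the uniqueness, and for $H'=H$ it is \eqref{eq_limit}.

Finally, let $X(m)>0$ and $t<0$. Iterating the equation for $H(\cdot-t)$ and using \eqref{eq_limit} gives
\[H(m-t)=\e^{-2t}H(m)+E_m\sum_{S\text{ cell}}H(m_S-t).\]
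The last term tends to $0$ as $t\uparrow0$. The resulting continuity from above along constants extends to continuity from below by applying the identity to $m+t$: the last term is then a sum over squares $S$ with $0<X_S\le|t|$ for the field started from $m$, dominated by $C\sum_{S\in T}\e^{4L(m_S)}$. This sum is integrable, by \eqref{eq_mean} and the iteration of \eqref{eq_tail} below, applied to the first $k$ generations. As $H$ is increasing, it is continuous on $\{X\ne0\}$. Both sides of \eqref{eq_W} are then continuous in $t$, and so they are equal.
\end{proof}

\section{A law of large numbers for finite trees}\label{sec_lln}
In this section $Q\le2$, and all bounds are uniform in $x>0$. By \eqref{eq_contr}, every measure $\mu$ on $\cM$, of mass $|\mu|$, satisfies
\begin{equation}\label{eq_tail}
\begin{aligned}
\mu M_Q(L>s)&\le4\mu(L>\tfrac32s)+C|\mu|\e^{-bs^2},\\
\mu M_Q(L'>s)&\le4\mu(L'>\tfrac94s)+C|\mu|\e^{-bs^2}.
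\end{aligned}
\end{equation}
Suppose that $\mu\le\mu_0+\mu M_Q$, that $L$ has Gaussian tails under $\mu_0$, and that $4^j\mu(L>(\frac32)^js)\to0$. Iterating the first inequality then gives $\mu(L>s)\le C(1+|\mu|)\e^{-bs^2}$. The analogous statement holds for $L'$.

\begin{lemma}\label{lem_conc}
Let $\ep>0$, let $F$ be tame and let $f$ be bounded and Lipschitz on $\cM$. On $\{N=n\}$, outside an event of $P^x$-probability at most $C\e^{-bn}$, the following hold.
\begin{enumerate}
\item $|\sum_{S\in\hat T}(F(\phi_S)-\bar F(m_S))|\le\ep n$, and the same with $T$ in place of $\hat T$.
\item $|\sum_{S\in\hat T\setminus\{\Sq\}}f(m_S)-\sum_{S\in T}M_Qf(m_S)|\le\ep n$.
\item The measure $\pi_T=\frac1n\sum_{S\in T}\delta_{m_S}$ satisfies $\pi_T(\e^{X/2})\le4$ and $\pi_T(L+L'>s)\le C_0s^{-2}$ for all $s>0$, where $C_0$ is a universal constant.
\end{enumerate}
\end{lemma}
\begin{proof}
We use Gaussian concentration: if $\Upsilon$ is $A$-Lipschitz along Cameron--Martin directions, then $E[\e^{s(\Upsilon-E\Upsilon)}]\le\e^{s^2A^2/2}$.

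1. Let $|S|=k$ and add to $\eta_{k+j}$ an element $g$ of its Cameron--Martin space. This changes $\phi_S$ by the function $\psi$ with constant Laplacian, zero average and the boundary values of $g\circ\tau_S$. Since $g$ has zero average on the squares of generation $k+j$, the trace and Poincar\'e inequalities on those squares give
\[|\psi|_l\le C\|\psi\|_{L^1(\Sq)}\le C\|g\circ\tau_S\|_{L^2(\partial\Sq)}\le C2^{-j/2}\|\nabla g\|_{L^2(S)}.\]
Consequently,
\[D_{k,j}=\sum_{S\in\hat T_k}\big(E[F(\phi_S)\mid\cG_{k+j+1}]-E[F(\phi_S)\mid\cG_{k+j}]\big)\]
satisfies $E[\e^{sD_{k,j}}\mid\cG_{k+j}]\le\exp(Cs^22^{-j}\#\hat T_k)$. For fixed $j$, the associated exponential supermartingale in $k$ yields
\[P^x\Big(N=n,\ \Big|\sum_kD_{k,j}\Big|>\tfrac17\ep n2^{-j/4}\Big)\le2\exp(-b\ep^2n2^{j/2}).\]
Sum over $j\ge0$. The argument for $T$ is identical.

2. This is the same argument with a single increment, using \eqref{eq_CM}.

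3. The first bound follows from \eqref{eq_path}. By \eqref{eq_CM}, $(\sum_{T_k}e_S^2)^{1/2}$ is a $C$-Lipschitz function of $\eta_k$, with conditional mean at most $C(\#T_k)^{1/2}$. Hence $E[\exp(b\sum_{T_k}e_S^2)\mid\cG_k]\le\e^{C\#T_k}$, and we may assume that $L'(m_\Sq)^2+\sum_Te_S^2\le Cn$.

If $L'(m_S)>4s$, then by \eqref{eq_contr} either $L'(m_\Sq)>2^{|S|}s$, or the ancestor $R$ lying $j$ generations above $S$ has $e_R>2^js$ for some $j\ge1$. A square has $4^j$ descendants $j$ generations below it. The number of such $S\in T$ is therefore at most $\frac43s^{-2}(L'(m_\Sq)^2+\sum_Te_R^2)\le Cns^{-2}$.

Finally, $m_S$ is within $CL'(m_S)$ of an affine function in $C^1$. Considering the child in the direction of its gradient, we get for $X_S>0$
\begin{equation}\label{eq_grad}
L(m_S)\le C\Big(1+L'(m_S)+e_S+\max_{S'\text{ child of }S}(X_{S'})_+\Big).
\end{equation}
This gives the bound for $L$.
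\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop_barrier}]
Fix $Q<2$. Choose $t$ so large that property 3 forces half of the mass of $\pi_T$ to lie in the compact set $\{0\le X\le t-1,\ L\le t\}$. Let $D$ be an interior square of generation $2$, with parent $R$. Put
\[F(\phi)=\min\big(1,(t-X(\phi))_+\big)\,\bE_\phi[\Ind_{X_R>t}\,v_t(\phi_D)].\]
Then $F\le\rho_t$ on $\{X>0\}$, and $F$ is tame by Lemma \ref{lem_shift}. By Fact \ref{fact_thick} and a Cameron--Martin shift, $F>0$ on $\{X<t\}$. Thus $\bar F$ is bounded below on the compact set. By Lemma \ref{lem_conc}, $\sum_T\rho_t(\phi_S)\ge bn$ on $\{N=n\}$, outside an event of exponentially small probability. Lemma \ref{lem_hazard} now shows that $P^x(N=n)$ is exponentially small.
\end{proof}

\begin{proposition}\label{prop_lln}
The stationary law $\pi$ exists. For every tame $F$ and every $\ep>0$ there are $Q_0<2$, $b$ and $C$ such that, for all $Q\in[Q_0,2]$, $x>0$ and $n\ge1$,
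\[P^x\Big(N=n,\ \Big|\sum_{S\in\hat T}F(\phi_S)-n\hat\pi(\bar F)\Big|>\ep n\Big)\le C\e^{-bn}.\]
\end{proposition}
\begin{proof}
Let $Q_j\to2$ with $Q_j\le2$, let $n_j\to\infty$ and $x_j>0$, and let $A_j\subset\{N=n_j\}$ be events of probability at least $\e^{-n_j/j}$. Fix a countable convergence-determining family of bounded Lipschitz functions on $\cM$. By Lemma \ref{lem_conc} and a diagonal argument, for large $j$ we can pick an outcome in $A_j$ such that property 3 holds, and such that the error in property 2 is $o(n_j)$ for each function of the family.

By property 3, the measures $\pi_T$ converge along a subsequence to a probability measure $\pi$ on $\cM$. By property 2, the measures $\hat\pi_T=\frac1n\sum_{\hat T}\delta_{m_S}$ converge to $\pi M$. Since $\pi M(X=0)=0$ and $\pi_T=\Ind_{X>0}\hat\pi_T$, we have $\pi=\Ind_{X>0}\pi M$.

By lower semicontinuity, $\pi$ satisfies the bounds of property 3. As $(9/4)^2>4$, the second line of \eqref{eq_tail} can be iterated, and $L'$ has Gaussian tails under $\pi$. By \eqref{eq_grad} and $\pi(\e^{X/2})\le4$, the variable $L$ has exponential tails. The first line of \eqref{eq_tail} improves them to Gaussian tails. Hence $\pi$ is a stationary law.

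By Proposition \ref{prop_barrier}, such events $A_j$ exist with $Q_j=2$. This proves existence. By uniqueness, no such sequence can consist of events on which $\hat\pi_T$ is at bounded-Lipschitz distance more than $\ep$ from $\hat\pi$. These events therefore have probability at most $C\e^{-bn}$, uniformly in $x$ and in $Q$ near $2$. Property 1 completes the proof.
\end{proof}

\section{Proof of Theorem \ref{th_cross}}\label{sec_cross}
We will need the theorem for slightly more general initial conditions. Call a probability measure $P$ \emph{regular} if it has a bounded density $g(\phi_\Sq)$ with respect to a mixture $P^\circ$ of the laws $P^x$ over a bounded set of $x>0$. Proposition \ref{prop_lln} clearly holds for regular laws.

\begin{lemma}\label{lem_H}
The function $H$ of Proposition \ref{prop_linear} exists. After multiplying $\Lambda$ by a factor bounded away from $0$ and $\infty$, we have $\bar v_0(m_Q)/\Lambda\to H(m)$ whenever $m_Q\to m$ and $X(m)\ne0$.
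\end{lemma}
\begin{proof}
The functions $H_Q=\bar v_0/\Lambda$ are increasing and bounded by $C\e^{\frac52\sup m}$. Any sequence $Q\uparrow2$ has a subsequence along which they converge on a countable dense set. Let $H_0(m)$ be the supremum of these limits over the elements $m'$ of the set with $m'<m$ everywhere. Then $H_0(m-\delta)\uparrow H_0(m)$ as $\delta\downarrow0$, and for $\delta>0$,
\[H_0(m)\le\liminf H_Q(m_Q)\le\limsup H_Q(m_Q)\le H_0(m+\delta).\]
We know that $H_Q=\Ind_{X>0}M_QH_Q-o(1)$. For $X(m)>2\delta$, this gives $H_0(m)\ge MH_0(m-\delta)$ and $H_0(m-2\delta)\le MH_0(m)$. Hence $H_0$ is a solution with source $0$. By Lemma \ref{lem_survival}, it is positive on $\{X>0\}$. It is therefore a positive multiple of $H$. It remains to replace $\Lambda$ by $\bar v_0(1)/H(1)$.
\end{proof}

From now on, $\Lambda$ is normalised in this way.

\begin{lemma}\label{lem_regular}
For a regular law $P$, the limit $\sfr=\lim P(N=\infty)/\Lambda$ exists in $(0,\infty)$. For all $t\in\R$,
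\[\lim_{k\to\infty}\limsup_{Q\uparrow2}\Big|\Lambda^{-1}E\sum_{S\in T_k}v_t(\phi_S)-\sfr\e^{-2t}\Big|=0.\]
\end{lemma}
\begin{proof}
The $\sigma$-field $\cF_0$ is generated by $h(\Sq)$ and the averages over the dyadic squares outside $\Sq$. So $g$ is an almost sure limit of uniformly bounded variables $g_j$, each measurable with respect to both $\cF_0$ and $\cG_j$. For $k\ge j$, Lemma \ref{lem_H} gives
\[\Lambda^{-1}E^\circ\Big[g_j\sum_{T_k}v_t(\phi_S)\Big]=\Lambda^{-1}E^\circ\Big[g_j\sum_{T_k}\bar v_0(m_S-t)\Big]\to E^{\circ,*}\Big[g_j\sum_{T_k}H(m_S-t)\Big].\]
We have $E^*_m\sum_{T_k}H(m_S-t)\le H(m-(t\wedge0))$. By \eqref{eq_limit} and dominated convergence, the right-hand side therefore tends to $\sfr_j\e^{-2t}$ as $k\to\infty$, where $\sfr_j=E^{\circ,*}[g_j\sum_{T_j}H(m_S)]$. By \eqref{eq_bonf} with $t=0$, we have $\sfr_j=\lim E^\circ[g_j;N=\infty]/\Lambda$.

On $\mathcal S_{k,t}$, a $(t\wedge0)$-ray starts at $\Sq$. By \eqref{eq_bonf} and \eqref{eq_envelope}, replacing $g_j$ by $g$ thus causes an error which, as $Q\uparrow2$, is at most $CE^\circ[|g-g_j|\e^{\frac52\sup m_\Sq}Y]$. This does not depend on $k$, and it tends to $0$ as $j\to\infty$. Positivity of $\sfr$ follows from Lemma \ref{lem_survival}.
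\end{proof}

\begin{lemma}\label{lem_approx}
Fix $t\ne0$. For each $l\ge2$ there is a tame function $F_l$, defined for $Q$ near $2$, with $0\le\Lambda F_l\le\rho_t$ and the following property. If $\mu_Q$ are measures on $\cM$ for which $\mu_Q(\e^{5L})$ and the density of $X$ are uniformly bounded, then
\[\lim_{l\to\infty}\limsup_{Q\uparrow2}\mu_Q(\bar\rho_t/\Lambda-\bar F_l)=0.\]
In particular, $\delta_l:=\limsup_{Q\uparrow2}\big|\hat\pi(\bar F_l)-2|t|\e^{-2t}\big|$ tends to $0$.
\end{lemma}
\begin{proof}
Let $\mathcal R$ be the set of squares of generation $l$ whose ancestors of generations $1,\dots,l$ all have height greater than $t$. Then $w_t(\phi)=\bE_\phi[1-\prod_{R\in\mathcal R}(1-v_t(\phi_R))]$. Take a Lipschitz function $0\le\vartheta_l\le\Ind_{I_t}$, equal to $\Ind_{I_t}$ outside a set of length $1/l$. For a constant $A_l$, put
\[F_l(\phi)=(1-\tfrac1l)\,\vartheta_l(X(\phi))\,\bE_\phi\sum_{R\in\mathcal R\text{ interior}}\min\big(v_t(\phi_R)/\Lambda,\,A_l\big).\]
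This is tame by Lemma \ref{lem_shift}, and $\Lambda F_l\le\rho_t$ as soon as $4^l\Lambda A_l\le1/l$. Conversely, $\bar\rho_t/\Lambda-\bar F_l$ is at most
\[(\Ind_{I_t}-\vartheta_l+\tfrac1l)\frac{\bar\rho_t}\Lambda+E_m\sum_{|R|=l\text{ not interior}}\frac{v_t(\phi_R)}\Lambda+E_m\sum_{|R|=l}\Big(\frac{v_t(\phi_R)}\Lambda-A_l\Big)_+.\]
Consider the set $\{X\in I_t,\ L\le s\}$. The first term has integral $O(1/l)$ over it. The second is $O(2^{-l/2})$ on it, by \eqref{eq_envelope} and \eqref{eq_moment}, because there are $O(2^l)$ non-interior squares. By \eqref{eq_envelope}, we can choose $A_l$ so that the third is at most $1/l$ whenever $\sup m\le l$. Finally, $\bar\rho_t/\Lambda\le C\e^{4L}$, so the set $\{L>s\}$ contributes $O(\e^{-s})$.

The last assertion follows from \eqref{eq_W}, since $\bar w_t/\Lambda\to MH(\cdot-t)$.
\end{proof}

Let $P$ be regular. Take $t=1$, fix $l$ large and put $\Sigma=\sum_TF_l(\phi_S)$. By Lemma \ref{lem_hazard},
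\[\Lambda E[\Sigma;N<\infty]\le E[\e^{\Lambda\Sigma}-1;N<\infty]\le P(N=\infty)\le C\Lambda.\]
By Proposition \ref{prop_lln}, $\Sigma\ge bn$ on $\{N=n\}$, outside an event of probability $C\e^{-bn}$. Hence, uniformly for $Q$ near $2$,
\begin{equation}\label{eq_apriori}
E[N;N<\infty]\le C\quad\text{and}\quad E[1\wedge\Lambda N]\le C\Lambda.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th_cross}, for any regular law]
The case $u=0$ is contained in Lemma \ref{lem_regular}. Let $u>0$ and $t=-u/2$, so that $\lambda=2|t|\e^{-2t}$. The event $\mathcal S_{k,t}$ holds if $N=\infty$. If $N<\infty$, it holds exactly when a $t$-ray starts at a cell of generation greater than $k$. By the branching property,
\[P(\mathcal S_{k,t})=E\Big[1-\Ind_{N<\infty}\prod_{S\in\hat T,\,|S|>k}(1-\rho_t(\phi_S))\Big].\]
We claim that, with the convention $\e^{-\infty}=0$,
\begin{equation}\label{eq_claim}
\lim_{k\to\infty}\limsup_{Q\uparrow2}\Lambda^{-1}\big|P(\mathcal S_{k,t})-E[1-\e^{-\lambda\Lambda N_{\ge k}}]\big|=0.
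\end{equation}

Fix $y>0$. By \eqref{eq_apriori}, the event $\{y/\Lambda<N<\infty\}$ contributes at most $C/y$ to \eqref{eq_claim}. On $\{N\le y/\Lambda\}$ we first replace $\rho_t$ by $\Lambda F_l$. Let
\[\mu^0_Q=E^\circ\sum_{j\ge0}\Ind_{N_{<j+1}\le y/\Lambda}\sum_{S\in T_j}\delta_{m_S},\qquad\mu_Q=\mu_Q^0M_Q.\]
The indicator is $\cG_j$-measurable, so the replacement costs at most $\|g\|_\infty\,\mu_Q(\bar\rho_t/\Lambda-\bar F_l)$. By \eqref{eq_apriori}, the mass of $\mu_Q^0$ is at most $C(1+y)$. This measure involves finitely many generations, and it is dominated by $\mu_Q$ plus the law of $m_\Sq$. By \eqref{eq_tail}, $L$ has uniformly Gaussian tails under $\mu_Q$. The density of $X$ under $\mu_Q$ is uniformly bounded too. By Lemma \ref{lem_approx}, the cost vanishes as $Q\uparrow2$ and then $l\to\infty$, uniformly in $k$.

Next, put $\Sigma_k=\sum_{S\in\hat T,|S|>k}F_l(\phi_S)$. Replacing $\prod(1-\Lambda F_l)$ by $\e^{-\lambda\Lambda N_{\ge k}}$ costs at most
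\[E\big[|\Sigma_k-\lambda N_{\ge k}|;N<\infty\big]+C_l\Lambda.\]
Let $\ep>0$ and choose $n_0$ large, depending on $\ep$, $k$ and $l$. By Proposition \ref{prop_lln} and \eqref{eq_apriori}, the event $\{n_0<N<\infty\}$ contributes at most $C(\delta_l+\ep)$ in the limit $Q\uparrow2$. In the same limit, $\{N\le n_0\}$ contributes at most $C_lE^*[N_{\ge k}]$, which tends to $0$ as $k\to\infty$. Letting $\ep\to0$, $k\to\infty$, $l\to\infty$ and $y\to\infty$, in this order, proves \eqref{eq_claim}.

The tree is almost surely finite at $Q=2$, and it does not change for $Q$ close enough to $2$. By bounded convergence,
\[\Lambda^{-1}E\big[\e^{-\lambda\Lambda N_{\ge k}}-\e^{-\lambda\Lambda N}\big]\to\lambda E^*[N_{<k}].\]
Combining this with \eqref{eq_claim}, \eqref{eq_bonf} and Lemma \ref{lem_regular}, we obtain the limit $\lambda E^*[N]+\sfr\e^u$.
\end{proof}

\section{Preliminaries for the proof of Theorem \ref{th_main}}\label{sec_prelim}
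Theorem \ref{th_cross} concerns trees of size of order $1/\Lambda$, and says nothing about $n\to\infty$ for fixed $c$. To reach that regime, we cut the tree at places where both the field and the graph distance regenerate.

\subsection{Necks}
Let $R_0=\Sq$. For $1\le j\le18$, let $R_j$ be the square of generation $j$ whose right side contains the point $(\frac12,\frac13)$, and put $D=R_{18}$. The \emph{collar} is the set of the siblings of $R_1,\dots,R_{18}$. The \emph{gate} is the collar square $[\frac12,1]\times[0,\frac12]$. Let $\mathcal A$ be the event that
\[X_{R_j}>1\ \ (1\le j\le17),\qquad0<X_D<\tfrac12,\qquad\text{all collar squares have height}\le0.\]
These notions are transported to any square $S$ by $\tau_S$.

\begin{lemma}\label{lem_gate}
Suppose that $N<\infty$, $S\in T$ and $\mathcal A$ holds for $S$. Then every collar cell is within distance $3$ of the gate. Every geodesic of $\mathsf G$ from a cell outside $S$ to a cell inside $\tau_S(D)$ passes through the gate.
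\end{lemma}
\begin{proof}
The three collar cells of each generation are connected, and one of them is the gate or is adjacent to it. This gives the first claim. Since $\frac13=0.0101\ldots$ in base $2$, the only cell outside $R_j$ which touches $R_{j+2}$ is the gate, for $j\ge1$. Hence two adjacent collar cells, other than the gate, differ by at most $2$ in generation. For the same reason, a crossing which avoids the gate contains a path in the collar from generation at most $3$ to generation at least $17$. That path has length at least $7$, while its endpoints are at distance at most $6$.
\end{proof}

\begin{lemma}\label{lem_minor}
There are a probability measure $\nu$ on $\cE$, carried by $\{0<X<\frac12\}$, and a tame function $f_0\ge0$, positive exactly on $\{\frac12<X<1\}$, neither depending on $Q$, such that for $Q$ near $2$,
\[\bP_\phi(\mathcal A,\ \phi_D\in\cdot\,)\ge f_0(\phi)\,\nu.\]
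The law $P_\nu=\int\bP_\phi\,\nu(\dd\phi)$ is regular.
\end{lemma}
\begin{proof}
Work first at $Q=2$ under the measure $\int_\R P^x\dd x$, and write the field on $\Sq$ as $\phi_0+\xi$. Let $\mathcal A_0$ be the event that $\mathcal A$ holds, that $X_{R_j}>\frac65$ for $0\le j\le17$, that $|\phi_0|_{18}\le A$, and that the Dirichlet pairing satisfies $|\langle\xi,g\rangle|\le A\|g\|_{C^3}$ for all test functions $g$. Since $\frac54<a$, the heights $X_{R_j}=\frac54$ and $X_D=\frac14$ are compatible with a strictly negative collar. So $\mathcal A_0$ has positive and finite mass for large $A$. Let $\nu$ be the normalised law of $\phi_D$ on $\mathcal A_0$. By scale invariance, $\phi_D$ and $\phi_\Sq$ have the same distribution under $\int_\R P^x\dd x$. Hence $P_\nu$ is regular.

Now let $X(\phi)<1$ and $18\ep_Q\le\frac15$. For $\phi_0$ as above, put $\psi=\phi_0-\phi-18\ep_Q$, so that $X(\psi)\ge0$. Apply Lemma \ref{lem_shift} with $S_0$ the gate. If $\phi_0+\xi$ satisfies $\mathcal A_0$ at $Q=2$, then $\phi+\xi+g_\psi$ satisfies $\mathcal A$ at parameter $Q$, with the same state at $D$. On $\mathcal A_0$, the Cameron--Martin density is at least $b\exp(-C|\phi|_{18}^2)$. Integrating over $\phi_0$ gives the inequality, with $f_0(\phi)$ a small multiple of $(X(\phi)-\frac12)_+(1-X(\phi))_+\exp(-C|\phi|_{18}^2)$.
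\end{proof}

Using independent uniform variables, we \emph{mark} each $S\in T$ for which $\mathcal A$ holds. The probability of the mark is the density of $f_0(\phi_S)\nu$ with respect to $\bP_{\phi_S}(\mathcal A,\phi_D\in\cdot\,)$, evaluated at the state of $\tau_S(D)$. If $S$ is marked, we call $\tau_S(D)$ a \emph{neck}. Given $\phi_S$, the square $S$ is thus marked with probability $f_0(\phi_S)$, and in that case the state of its neck has law $\nu$.

\subsection{Blobs}
The \emph{root blob} $T'$ is obtained from $T$ by deleting all necks and their descendants. Let $N'=\#T'$, and let $K\le N'$ be the number of marked squares in $T'$. The \emph{shape} of the blob is $T'$ together with its marks.

\begin{lemma}\label{lem_indep}
On $\{N'<\infty\}$, conditionally on the shape of $T'$ and on the fine states of its squares of height at most $1$, the subdivisions of its $K$ necks are independent, with law $P_\nu$.
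\end{lemma}
\begin{proof}
Fix a shape, with marked squares $S_1,\dots,S_K$; these do not overlap. Suppose that each $S_i$ is in $T$ and has height in $(\frac12,1)$. Let $S$ be a strict ancestor of some of them. If one of these is not strictly inside $\tau_S(D)$, then $\mathcal A$ fails for $S$, because of the prescribed heights. Otherwise the mark of $S$ does not involve the $\xi_{S_i}$. Moreover, the squares of $T'$ strictly inside $S_i$ have height greater than $1$. The conditioning therefore consists of information independent of the $\xi_{S_i}$, together with the events that each $S_i$ is marked. The branching property gives the claim.
\end{proof}

Let $\bar N=E^*_\nu[N]$, which is finite by \eqref{eq_mean}, and let $\Gamma(F)=E^*_\nu\sum_TF(\phi_S)$. We write $U\simeq U'$ if for every $\ep>0$ there are $Q_0<2$, $b$ and $C$ such that
\[P(N'=n,\ |U-U'|>\ep n)\le C\e^{-bn}\]
for all $Q\in[Q_0,2)$ and all $n$, where $P$ is $P_\nu$ or any $P^x$.

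\begin{lemma}\label{lem_blob}
If $F$ is tame and vanishes outside $\{0<X\le1\}$, then
\[\sum_{S\in T'}F(\phi_S)\simeq\hat\pi(\bar F)(N'+\bar NK)-\Gamma(F)K.\]
Furthermore, $K\simeq\theta N'$ for a constant $\theta>0$.
\end{lemma}
\begin{proof}
Let $A_n$ be the event that $N'=n$ and that the first relation fails by more than $\ep n$. Under $P_\nu(\,\cdot\mid N\le A)$, the means of $N$ and of $\sum_TF(\phi_S)$ are arbitrarily close to $\bar N$ and $\Gamma(F)$, if $A$ is large and then $Q$ is close to $2$.

Condition on $A_n$ and require all $K$ subtrees to have size at most $A$. By Lemma \ref{lem_indep}, this has probability at least $P_\nu(N\le A)^n$. By Chebyshev's inequality, for large $n$, with conditional probability at least $\frac12$ we then have
\[n\le N\le(2+\bar N)n\quad\text{and}\quad\Big|\sum_{S\in\hat T}F(\phi_S)-\hat\pi(\bar F)N\Big|>\ep n/2.\]
By Proposition \ref{prop_lln}, the last event has probability at most $C\e^{-bn}$, with $b$ independent of $A$. Choosing $A$ with $P_\nu(N\le A)\ge\e^{-b/2}$ gives $P(A_n)\le C\e^{-bn/2}$.

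Given $\cF_k$ and the marks up to generation $k-18$, the squares of $T'$ of generation $k$ are marked independently, with probabilities $f_0(\phi_S)$. Hoeffding's inequality, applied to each residue class of generations modulo $18$, gives $K\simeq\sum_{T'}f_0(\phi_S)$. With $p_0=\hat\pi(\bar f_0)>0$, we get
\[(1+\Gamma(f_0)-\bar Np_0)\,K\simeq p_0N'.\]
If the coefficient of $K$ is positive, this defines $\theta$. If it is not, then $P(N'=n)\le C\e^{-bn}$ and any $\theta>0$ will do.
\end{proof}

\subsection{Two classical results}
The first result is the smooth implicit-function schema \cite[Theorem VII.3]{FS}.

\begin{fact}\label{fact_FS}
Let $B(z,y)$ be a power series with non-negative coefficients, not affine in $y$, with $B(0,y)=0$. Suppose that it converges in an open polydisc containing a point $(z_c,y_c)$ with positive coordinates, at which $B=y_c$ and $\partial_yB=1$. Let $G(z)=\sum_{n\ge1}G_nz^n$ solve $G=B(z,G)$, and suppose that all $G_n$ are positive. Then $G$ has radius of convergence $z_c$, and $z_c$ is its only singularity on the circle of convergence. In a slit neighbourhood of $z_c$,
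\[G(z)=y_c-C\sqrt{1-z/z_c}+O(1-z/z_c)\]
with $C>0$, and $G_n\sim Cz_c^{-n}/(2\sqrt{\pi n^3})$.
\end{fact}

The second combines \cite[Theorem 24.2]{Bil} with \cite{Ver}.

\begin{fact}\label{fact_exch}
Let $(\xi_{n,i})_{i\le k_n}$ be exchangeable for each $n$. Suppose that $\sum_i\xi_{n,i}\to0$, $\sum_i\xi_{n,i}^2\to1$ and $\max_i|\xi_{n,i}|\to0$ in probability. Then the partial sum process converges in law to a Brownian bridge. Its cyclic shift at the first minimum converges to a normalised Brownian excursion.
\end{fact}

\section{Proof of Theorem \ref{th_main}}\label{sec_main}
Define
\[G(z)=E_\nu[z^N;N<\infty],\qquad B(z,y)=E_\nu[z^{N'}y^K;N'<\infty],\]
and define $G_x$ and $B_x$ likewise under $P^x$. By Lemma \ref{lem_indep},
\begin{equation}\label{eq_GB}
G(z)=B(z,G(z)),\qquad G_x(z)=B_x(z,G(z)).
\end{equation}
The difficulty is to exclude that $G$ inherits its singularity from $B$, in which case a large surface could contain a macroscopic blob. We do this with Lemma \ref{lem_hazard}. For the whole tree, that lemma gives the decay rate $2t\e^{-2t}\Lambda$, which is largest at $t=\frac12$ and matches the singularity in Theorem \ref{th_cross}. For a blob, a value $t>\frac12$ does strictly better.

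\subsection{The singularity}
Let $\sfr$ be the constant of Lemma \ref{lem_regular} for $P_\nu$. Put
\[\lambda(u)=u\e^u,\qquad\Psi(u)=\bar N\lambda(u)+\sfr\e^u,\qquad\ell(u)=\lambda(u)+\theta\Psi(u).\]
We have $\ell'(u)=\e^u((1+\theta\bar N)(1+u)+\theta\sfr)$. Since $\theta\sfr>0$, we can fix $u_1\in(-2,-1)$ such that $\ell$ is strictly increasing on $[u_1,\infty)$. The curve $(\lambda(u),\Psi(u))$, $u>u_1$, then lies in
\[\Omega=\{(\lambda,\psi)\in\mathbb C^2:\operatorname{Re}(\lambda+\theta\psi)>\ell(u_1)\}.\]

\begin{lemma}\label{lem_domain}
Fix a compact subset of $\Omega$. For $Q$ close enough to $2$, the series $B$ and all the series $B_x$ converge absolutely at $(\e^{-\Lambda\lambda},\e^{-\Lambda\psi})$, for every $(\lambda,\psi)$ in this set. Moreover, the functions
\[\bfr_Q(\lambda,\psi)=\Lambda^{-1}\big(1-B(\e^{-\Lambda\lambda},\e^{-\Lambda\psi})\big)\]
are bounded on it, uniformly in $Q$.
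\end{lemma}
\begin{proof}
Let $t=-u_1/2\in(\frac12,1)$ and take $F_l$ from Lemma \ref{lem_approx}. Suppose that $S\in T$ has generation less than $k$ and height at most $t$, and that a $t$-ray starts at one of its children. This ray passes through a square of $T_k$ whose last ancestor of height at most $t$ is $S$. Hence
\[E_\nu\sum_{S\in T,\,|S|<k}\rho_t(\phi_S)\le E_\nu\sum_{S\in T_k}v_t(\phi_S).\]
As $F_l$ is tame and $\bar N<\infty$, Lemma \ref{lem_regular} implies $\limsup_{Q\uparrow2}\Gamma(F_l)\le\sfr\e^{-2t}$. Now observe that
\[2t\e^{-2t}(1+\theta\bar N)-\theta\sfr\e^{-2t}=-\ell(u_1).\]
Put $\Sigma'=\sum_{T'}F_l(\phi_S)$. By Lemmas \ref{lem_approx} and \ref{lem_blob}, we can fix $l$ so large that, for $Q$ near $2$,
\[-\operatorname{Re}(\lambda N'+\psi K)\le\Sigma'\quad\text{for all $(\lambda,\psi)$ in the compact set},\]
on $\{N'=n\}$ outside an event of probability at most $C\e^{-bn}$. Where this inequality holds,
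\[\big|\e^{-\Lambda(\lambda N'+\psi K)}-1\big|\le C(1\wedge\Lambda N')+(\e^{\Lambda\Sigma'}-1).\]
Necks have height less than $t$, so Lemma \ref{lem_hazard} applies to $T'$ and gives
\[E[\e^{\Lambda\Sigma'}-1;N'<\infty]\le P(N'=\infty)\le P(N=\infty).\]
The exceptional events contribute at most $\sum_nC\Lambda n\e^{C\Lambda n-bn}\le C\Lambda$, because $\Lambda\to0$ while $b$ is fixed. This proves convergence under $P_\nu$ and under every $P^x$. The uniform bound follows from \eqref{eq_apriori}.
\end{proof}

\begin{proposition}\label{prop_fold}
For $Q$ close enough to $2$, there is a point $(z_c,y_c)$ with positive coordinates at which $B=y_c$ and $\partial_yB=1$. It lies in an open polydisc of convergence of $B$ and of all the $B_x$. Moreover, $\log z_c\sim\Lambda/\e$.
\end{proposition}
\begin{proof}
It is enough to show that every sequence $Q\uparrow2$ has a subsequence along which this holds. By Lemma \ref{lem_domain} and Montel's theorem, we may assume that $\bfr_Q$ converges locally uniformly on $\Omega$ to a holomorphic function $\bfr$. By \eqref{eq_GB} and Theorem \ref{th_cross} for $P_\nu$,
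\[\bfr(\lambda(u),\Psi(u))=\Psi(u)\]
for $u>0$. By analytic continuation, this holds for all $u>u_1$.

At $u=-1$ we have $\lambda'=0$, $\lambda''>0$ and $\Psi'=\sfr/\e>0$. Differentiating once and twice, we find that at the point $(\lambda(-1),\Psi(-1))$,
\[\partial_\psi\bfr=1,\qquad\lambda''\,\partial_\lambda\bfr+(\Psi')^2\,\partial_\psi^2\bfr=0.\]
At real points $\partial_\lambda\bfr\ge1$, because $N'\ge1$ and $N'$ is tight as $Q\uparrow2$. Hence $\partial_\psi^2\bfr<0$. So our point is a zero of the real map $(\bfr-\psi,\ \partial_\psi\bfr-1)$, with non-zero Jacobian $\partial_\lambda\bfr\,\partial_\psi^2\bfr$.

In the variables $(\lambda,\psi)$, the equations $B=y$ and $\partial_yB=1$ read
\[\bfr_Q-\Lambda^{-1}(1-\e^{-\Lambda\psi})=0,\qquad\partial_\psi\bfr_Q-\e^{-\Lambda\psi}=0.\]
The left-hand sides converge to that map locally in $C^1$. They therefore have a real zero $(\lambda_Q,\psi_Q)$ tending to $(\lambda(-1),\Psi(-1))$, which lies in the open set $\Omega$. Lemma \ref{lem_domain}, applied at a point with slightly smaller coordinates, provides the polydisc. Finally, $\log z_c=-\Lambda\lambda_Q\sim\Lambda/\e$.
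\end{proof}

This defines $c_*$. From now on $c\in(1,c_*)$ is fixed, and $\beta=\log z_c>0$.

Given the height of $\Sq$, the heights of any generation form a Gaussian vector with full support in the hyperplane fixed by their mean. A square of height in $(0,a]$ can have four negative children. It can also have one child of any prescribed height in $(0,a)$ and three negative children. Hence $P_\nu(N=n)>0$ for all $n\ge1$. For the same reason, with positive $P^x$-probability $T$ is finite and contains a square of height in $(\frac12,1)$, and so with positive probability it is finite and contains a marked square. Thus $\partial_yB_x(z_c,y_c)>0$. The series $B$ is not affine in $y$, for otherwise the two equations would force $B(z_c,0)=0$.

Fact \ref{fact_FS} therefore applies. By \eqref{eq_GB} and the transfer theorem \cite[Chapter VI]{FS},
\begin{equation}\label{eq_final}
P^x(N=n)\sim\partial_yB_x(z_c,y_c)\,P_\nu(N=n)\sim C\e^{-\beta n}n^{-3/2}.
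\end{equation}
This proves the first assertion of Theorem \ref{th_main} and the asymptotic for $\beta$.

\subsection{The scaling limit}
Let $n>2j$. The $P^x$-probability that $N=n$ and that a neck of the root blob carries a tree of size $n-j$ equals $P_\nu(N=n-j)$ times the coefficient of $z^j$ in $\partial_yB_x(z,G(z))$. By \eqref{eq_final}, the limits of the corresponding conditional probabilities sum to $1$. So, given $N=n$, all but a tight number of cells lie inside one neck. By Lemma \ref{lem_gate}, it suffices to treat $P_\nu(\,\cdot\mid N=n)$, with a collar added around the initial square.

\paragraph{Reduction to a tree.} Cutting at all necks, we obtain a plane tree of blobs. Assign each cell to the blob containing its parent, so that a blob owns $3N'+1-K$ cells. For a blob $v$, let $\mathsf g_v$ be the gate of the collar around it.

Let $v'$ be the $i$-th child of $v$. A geodesic visits no gate twice. By Lemma \ref{lem_gate}, a geodesic from $\mathsf g_v$ to $\mathsf g_{v'}$ therefore uses only cells of $v$ and of the collar around $v$. Its length $d_i(v)$ depends only on $i$ and on the shape of $v$, and $1\le d_i(v)\le CN'(v)$. Likewise, every cell of $v$ is within distance $CN'(v)$ of $\mathsf g_v$.

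Let $\mathsf d(v)$ be the sum of these lengths along the ancestral line of $v$. By Lemma \ref{lem_gate} again, the distance between a cell of $v$ and a cell of $v'$ is
\begin{equation}\label{eq_dist}
\mathsf d(v)+\mathsf d(v')-2\mathsf d(v\wedge v')+O(\max N'),
\end{equation}
where $v\wedge v'$ is the last common ancestor and the maximum is over all blobs. List the blobs in depth-first order as $v_1,\dots,v_{n'}$. For $i\le j$, the quantity $\mathsf d(v_i\wedge v_j)$ is within $O(\max N')$ of $\min_{i\le k\le j}\mathsf d(v_k)$.

\paragraph{The tilted law.} Let $\tilde P$ be the law on finite shapes with density $z_c^{N'}y_c^{K-1}$ with respect to $P_\nu$. By Proposition \ref{prop_fold}, it is a probability measure, $\tilde E[K]=1$, the variance $\sigma^2$ of $K$ is positive, and $N'$ has an exponential moment. By Lemma \ref{lem_indep}, our tree is the Galton--Watson tree with shapes of law $\tilde P$, conditioned on $\sum N'=n$. By \eqref{eq_final}, this event has probability of order $n^{-3/2}$. As in \cite{MM}, we may thus discard any event whose unconditioned probability is $o(n^{-3/2})$.

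Without the conditioning, the shapes in depth-first order are i.i.d. Chernoff bounds show that, with high conditional probability, $\max N'\le n^{1/4}$ and all partial sums of $N'$, $K$ and $(K-1)^2$ are within $o(n)$ of their means. In particular $n'\sim n/\tilde E[N']$, and the cells are asymptotically uniformly spread over the indices $1,\dots,n'$.

Given $n'$, the cycle lemma shows that a uniform cyclic shift of the sequence of shapes is an i.i.d.\ sequence conditioned on $\sum(K-1)=-1$ and $\sum N'=n$. It is therefore exchangeable. Put $\mathsf l(v_j)=\sum_{i<j}(K(v_i)-1)$. By Fact \ref{fact_exch}, the process $\mathsf l(v_{\lceil n's\rceil})/(\sigma\sqrt{n'})$, $0<s\le1$, converges in law for the uniform norm to a normalised excursion $\mathbf e$.

Both $\mathsf l(v)$ and $\mathsf d(v)$ are sums along the ancestral line of $v$. An ancestor which is left through its $i$-th child contributes $K-i$ to the first and $d_i$ to the second. Consider the probability measure $\tilde P(\text{shape})\Ind_{i\le K}$ on pairs (shape, $i$). Without the conditioning, the expected number of vertices at depth $k$ whose ancestral line lies in a given set equals the probability of that set for $k$ independent pairs with this law. Under this law, $K-i$ and $d_i$ have exponential moments, and their means are $\sigma^2/2$ and some $\bar d\ge1$. Hence, for each $\ep>0$, outside an event of probability $Cn\e^{-bn^{1/4}}$, every vertex $v$ at depth $k\le n$ satisfies
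\[|\mathsf l(v)-\sigma^2k/2|+|\mathsf d(v)-\bar dk|\le\ep k+n^{1/4}.\]

It follows that $\mathsf d(v_{\lceil n's\rceil})/\sqrt n$ converges in law to $\varkappa\mathbf e$ for the uniform norm, where $\varkappa=2\bar d/(\sigma\sqrt{\tilde E[N']})$. Match the cells, listed blob by blob, with consecutive intervals of $[0,1]$ of equal length. By \eqref{eq_dist}, the distance divided by $\varkappa\sqrt n$ converges uniformly to $\mathbf e(s)+\mathbf e(s')-2\min_{[s,s']}\mathbf e$, and the uniform measure corresponds to Lebesgue measure. This implies Gromov--Hausdorff--Prokhorov convergence and completes the proof of Theorem \ref{th_main}.\qed

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{lem_survival}}\label{app_survival}
For a square $R$, let $\xi^\circ_R$ be the component defined by the functions in $H^1_0(3R)$ with zero average on each of the nine squares that make up $3R$. It is a component of $\zeta_{|R|}$. If $R$ is interior, it is also a component of $\xi_\Sq$, and hence of $\xi^\circ=\xi^\circ_\Sq$. The field $\omega_R=(\zeta_{|R|}-\xi^\circ_R)\circ\tau_R$ has a piecewise constant Laplacian in $3\Sq$. It is thus a continuous Gaussian field on $\Sq$, independent of $m_R$, with a law not depending on $R$.

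Let $p(y)$ be the probability that the field $y+\xi^\circ$ gives $N=\infty$. The function $p$ is increasing and vanishes for $y\le0$. By Fact \ref{fact_thick}, it is positive for large $y$. We first show that there is $y_0>0$ such that, uniformly in $Q<2$,
\begin{equation}\label{eq_growth}
p(y)\le Cp(y_0)\e^{5y/2},\qquad y\in\R.
\end{equation}

Let $l$ be large, and put $\delta=0.24\,l\log2$ and $y_0=2l^{2/3}$. Choose at least $b4^l$ squares $R\subset[\frac14,\frac12]^2$ of generation $l$ such that the squares $3R$ do not overlap. For $y\ge y_0$, call $R$ \emph{good} if it belongs to the tree of $y+\xi^\circ$ and $\inf_R(\xi^\circ-\xi^\circ_R)\ge al+\delta$. These events are jointly independent of the fields $\xi^\circ_R$.

The field $\zeta_0-\xi^\circ_R$ has averages of variance $O(l)$ on the ancestors of $R$. Its oscillation on $R$ is tight, by \eqref{eq_contr}. By Anderson's inequality, with probability at least $\frac12$, the averages of $\xi^\circ$ on these ancestors and the supremum of $|\xi^\circ-\xi^\circ_R|$ on $R$ are all at most $l^{2/3}$ in absolute value. With $z_R$ the centre of $R$, let
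\[g(z)=\tfrac94\log_+\frac1{8\max(|z-z_R|,\,3\cdot2^{-l})},\]
and make its average zero by subtracting a bump supported in $(\frac34,1)^2$. Then $g\in\cH(\Sq)$, it is constant on $3R$, and $\|g\|^2=\frac{81}{16}l\log2+O(1)$. Its average on the ancestor of generation $j$ is at least $\frac94j\log2-C$. After adding $g$ to $\xi^\circ$, the square $R$ is therefore good with probability at least $\frac12$.

By the Cameron--Martin formula, $P(R\text{ is good})\ge2^{-81l/32+o(l)}$. The expected number of good squares is thus at least $2^{-17l/32+o(l)}$. As $\frac{17}{32}<0.6$, we can fix $l$ such that this exceeds $2\e^{-5\delta/2}$. Given the good squares, each survives independently with probability at least $p(y+\delta)$. Since $1-(1-p)^k\ge\frac k2\min(p,4^{-l})$ for $k\le4^l$, we obtain
\[p(y)\ge\e^{-5\delta/2}\min\big(p(y+\delta),4^{-l}\big),\qquad y\ge y_0.\]
By induction, $\min(p(y_0+j\delta),4^{-l})\le\e^{5j\delta/2}p(y_0)$. This gives \eqref{eq_growth}.

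Put $\Lambda=p(y_0)$, which is positive by \eqref{eq_growth}. For a suitable constant $C$, we have $\Lambda\le2\bar v_0(y_0+C)$. The right-hand side tends to $0$, because at $Q=2$ the tree is almost surely finite and no height is zero.

Let $Q\ge1.9$. By \eqref{eq_moment} with $\gamma=\frac52$, the sum of $E_m[\e^{\frac52\sup(m_R+\omega_R)}]$ over any $O(2^k)$ squares of generation $k$ is $O(2^{-k/2})$. In particular, almost surely no $0$-ray consists of non-interior squares only. Every $0$-ray starting at a child of $\Sq$ thus passes through an interior square $R$ with a non-interior parent. There are $O(2^k)$ such squares in generation $k$. Conditioning on everything except $\xi^\circ_R$ and using \eqref{eq_growth}, we get
\[w_0(\phi_\Sq)\le C\Lambda\sum_RE_m\big[\e^{\frac52\sup(m_R+\omega_R)}\,\big|\,\cF_0\big].\]
This proves \eqref{eq_envelope}, with $Y$ equal to $C$ times the last sum for $m=0$ and $Q=1.9$.

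For the lower bound, fix $R$ such that $3R$ lies in the interior of a child of $\Sq$. There is a function in $\cH(\Sq)$ which equals $1$ on $3R$ and has positive averages on the ancestors of $R$ other than $\Sq$. Shifting $\xi$ by a large multiple of it, we see that at $Q=2$, with positive $\bP_\phi$-probability, $R\in T$ and $\inf_R(\phi+\xi-\xi^\circ_R)\ge a|R|+y_0$. This event only grows as $Q$ decreases, and on it the conditional survival probability is at least $\Lambda$.\qed

\subsection{Proof of Lemma \ref{lem_mixing}}\label{app_mixing}
Write $\varrho=\varrho_\gamma\le2^{1/8}$. For $w\in\Sq$ and $y\in\R$, put $\Phi_j(w,y)=4^jE_y[F(m_S)]$, where $S$ is the square of generation $j$ containing $w$ and the initial state is the constant $y$. By \eqref{eq_moment},
\[|\Phi_j(w,y)|+|\partial_y\Phi_j(w,y)|\le C\varrho^j\e^{\gamma y}.\]
Replacing the initial state $m$ by the constant $m(w)$ changes $m_S$ by at most $2^{1-j}L(m)$. Hence
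\[M^jF(m)=\int_\Sq\Phi_j(w,m(w))\,\dd w+O_\gamma(2^{-j}\varrho^j).\]
Apply $M^i$, with $i$ large. By \eqref{eq_moment}, the error becomes $O_\gamma(2^{-j}\varrho^{i+j})$. By \eqref{eq_var}, the main term becomes
\[\sum_{|S|=i}\int_\Sq E\,\Phi_j\Big(w,\ m(\tau_Sw)-ia+\sqrt{i\log2+V(\tau_Sw)-V(w)}\,Z\Big)\,\dd w.\]
Replace $\tau_Sw$ by a uniform point $z$ of $S$. This changes the mean of the second argument by $O(2^{-i}L(m))$ and its standard deviation by $O(2^{-i}/\sqrt i)$. Therefore
\[M^{i+j}F=U_{i,j}+O_\gamma\big((2^{-i}+2^{-j})\varrho^{i+j}\big),\]
where
\[U_{i,j}(m)=4^i\iint_{\Sq^2}E\,\Phi_j\Big(w,\ m(z)-ia+\sqrt{i\log2+V(z)-V(w)}\,Z\Big)\,\dd z\,\dd w.\]
Clearly $U_{i+1,j}=JU_{i,j}$. Taking $i=\lceil k/2\rceil$ and $j=k-i$ proves the first assertion; bounded values of $k$ are covered by \eqref{eq_moment}.

If $F$ is homogeneous, then $\Phi_j(w,y)=\e^{2y}\Phi_j(w,0)$, and so $U_{i,j}$ is a multiple of $r_2$. If moreover $MF=F$, then $F=\lim_{i\to\infty}U_{i,i}$. This proves the second assertion.\qed

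\end{document}
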